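\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question*}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\LC}{\mathcal{L}}
\newcommand{\subg}[1]{\langle #1\rangle}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\renewcommand{\setminus}{\smallsetminus}

\begin{document}

\title[Hyperbolic germs and sharp $2$-transitivity]{An explicit non-split sharply $2$-transitive action, and Tits' splitting theorem without connectedness}
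\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that hyperbolic motions and reparametrizations together act sharply $2$-transitively on the germs of semialgebraic arcs at a point of the hyperbolic plane. This action is given by a single formula, has characteristic $0$, and is not split. A completed version of it is a non-discrete Polish group. In the opposite direction, we prove that every non-discrete, $\sigma$-compact, locally compact sharply $2$-transitive group of characteristic different from $2$ splits. This extends a theorem of Tits from connected to totally disconnected spaces. In an appendix we answer a question from Tent's ICM survey by showing that commutation need not be transitive on translations in characteristic $0$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let a group $G$ act on the left on a set $X$ with at least $k$ elements. The action is \textbf{sharply $k$-transitive} if $G$ acts regularly, that is, freely and transitively, on the $k$-tuples of distinct points. For a sharply $2$-transitive action one uses the following terms.
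\begin{itemize}
 \item The action is \textbf{split} if some normal subgroup of $G$ is regular on $X$.
 \item It has \textbf{characteristic $2$} if involutions fix no points.
 \item Otherwise, products of two distinct involutions are called \textbf{translations}. They all have the same order. The \textbf{characteristic} is this order if it is finite, and $0$ if it is not.
\end{itemize}
These terms are applied to a sharply $3$-transitive action through its point stabilizers. The basic split example is the affine group of a field. General sharply $2$-transitive groups correspond to \textbf{near-domains}, and the split ones to \textbf{near-fields}.

For a long time all sharply $2$-transitive groups were expected to split. This is known for
\begin{enumerate}[label=(\roman*)]
 \item finite groups, classified by Zassenhaus;
 \item $\sigma$-compact locally compact groups acting continuously on connected locally compact spaces, by Tits \cite{Tit52,Tit56};
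 \item linear groups, in characteristic $\neq 2$ \cite{GG14,GMS15};
 \item\label{i:GMS} groups of odd characteristic in which any three involutions generate a linear group \cite{GMS15}.
\end{enumerate}
See \cite{Ten26} for a survey. Rips, Segev and Tent \cite{RST17} found non-split groups in characteristic $2$. Examples followed in characteristic $0$ \cite{RT19,AT23,AG24}, in large odd characteristic \cite{AAT25}, and for $k=3$ in characteristic $2$ \cite{Ten16}. In characteristic $2$ the group can be a familiar one. It can be virtually free \cite{NS25} or a subgroup of $\mathrm{SL}_3(\Z)$ \cite{AA26}, and de la Nuez Gonz\'alez \cite{Nue26} treats large classes of acylindrically hyperbolic groups.

In all of this work the \emph{action} is the limit of an infinite sequence of free or generic choices. This leaves two questions. Does a non-split action occur naturally in geometry? Can it be continuous and non-discrete? We address both outside characteristic $2$, which is the range left out by \cite{Nue26}.

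\subsection{A non-split action on germs of arcs}
By a \textbf{germ} we mean the germ at $0^+$ of a semialgebraic function $(0,\epsilon)\to\mathbb C$. Let $\D$ be the set of germs tending to $0$. We view them as arcs issuing from the centre of the Poincar\'e disc.

\begin{thmx}\label{t:germs}
Let $a$ range over $\D$, let $u$ range over the germs with $|u|=1$, and let $f$ range over the positive real germs in $\D$. The maps
\begin{equation}\label{e:formula}
 z\ \longmapsto\ \frac{u\cdot (z\circ f)+a}{1+\bar a\,u\cdot (z\circ f)}
\end{equation}
form a group, which acts sharply $2$-transitively on $\D$. The action has characteristic $0$ and is not split. The subgroup generated by the involutions embeds in $\PGL_2$ of the field of germs.
\end{thmx}

The geometric reason is short. Orientation-preserving hyperbolic isometries act regularly on the ordered pairs of points at any given distance. The distance between two distinct arcs is a positive function tending to $0$, and exactly one reparametrization turns it into a prescribed such function. Splitting fails because the plane is curved.

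The mere existence of non-split groups in characteristic $0$ is the theorem of Rips and Tent \cite{RT19}. As far as we know, \eqref{e:formula} is the first closed-form non-split action in any characteristic. Its last property shows that criterion \ref{i:GMS} fails in characteristic $0$, even when all the involutions together generate a linear group.

The two ingredients are classical. The loop of hyperbolic translations has been studied as a candidate for the addition of a near-domain since Ungar's work \cite{Ung88}, notably by Karzel and Wefelscheid. See \cite{Kie02}, and \cite{KK95} for versions over power series. Hyperbolic geometry also guides \cite{CT23}. Twisting a multiplication by field automorphisms is Dickson's way of making near-fields. Our observation is that, on the infinitesimal disc, field automorphisms supply the dilations that hyperbolic geometry lacks.

\subsection{Topological groups and the main result}
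All spaces are Hausdorff. Outside characteristic $2$, connectedness can be removed from Tits' theorem, while local compactness cannot.

\begin{thmx}\label{t:main}
\leavevmode
\begin{enumerate}[label=(\arabic*)]
 \item\label{m:split} Let a $\sigma$-compact locally compact group $G$ act continuously and sharply $2$-transitively on a non-discrete locally compact space $X$. If the characteristic is not $2$, then the action is split.
 \item\label{m:polish} There is a Polish group $G$ with a continuous, non-split, sharply $2$-transitive action of characteristic $0$ on a Polish space without isolated points. The orbit map from $G$ to the space of pairs of distinct points is a homeomorphism.
\end{enumerate}
\end{thmx}

Non-discreteness is needed in \ref{m:split}, by \cite{RT19,AAT25}.

\begin{corx}\label{c:char0}
If the characteristic in Theorem~\ref{t:main}\ref{m:split} is $0$, then $X$ can be identified with $\R^n$ or $\Q_p^n$ in such a way that $G$ acts by affine maps and contains all translations of the vector space.
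\end{corx}

This reduces the classification in characteristic $0$ to that of linear groups acting regularly on non-zero vectors, for which see \cite{Kra03} over $\R$ and \cite{Gru89} over $\Q_p$.

\subsection{Two complements}
Theorem~\ref{t:germs} has no counterpart for $k=3$.

\begin{thmx}\label{t:three}
Let $G$ be an infinite sharply $3$-transitive group of characteristic $\neq2$. If the involutions having a fixed point generate a linear group, then $G$ is split.
\end{thmx}

The geometry developed in \cite{CT23} rests on commutation being a transitive relation on translations. This is automatic in odd characteristic. Whether it can fail in characteristic $0$ is listed as open in \cite[\S5]{Ten26}.

\begin{thmx}\label{t:commutation}
There is a sharply $2$-transitive group of characteristic $0$ containing translations $a,b,c$ such that $a$ commutes with $b$ and with $c$, but $b$ does not commute with $c$.
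\end{thmx}

\subsection{Potential lines of generalization}
We were not able to settle the following.

\begin{question*}
\leavevmode
\begin{itemize}
 \item Does Theorem~\ref{t:main}\ref{m:split} hold in characteristic $2$?
 \item Is there a non-split sharply $3$-transitive group of characteristic $\neq 2$? This is asked in \cite[\S4.3]{Ten26}. Theorem~\ref{t:three} only excludes examples of the kind constructed here.
\end{itemize}
\end{question*}

\subsection{Outline of the paper}
Section~\ref{s:prelim} collects the results we quote. Section~\ref{s:disc} proves Theorems~\ref{t:germs} and \ref{t:main}\ref{m:polish}.

Theorem~\ref{t:main}\ref{m:split} takes three steps. In Section~\ref{s:contraction} a measure argument yields an element that contracts a neighbourhood of a point. In Section~\ref{s:small} we show that the small translations generate a pro-$p$ group $T$. If $T$ were not abelian, the contraction would make the orbits of its derived series shrink at most exponentially, while the involutions would make them shrink doubly exponentially. In Section~\ref{s:proofs} we pass from the commutativity of $T$ to splitting, and then prove Corollary~\ref{c:char0} and Theorem~\ref{t:three}. Appendix~\ref{s:appendix} proves Theorem~\ref{t:commutation} and is independent of the rest.

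\section{Preliminaries}\label{s:prelim}

\subsection{Involutions and translations}
The following facts are standard; see \cite[\S4.1]{Ten26}. The last one is due to B.~H.~Neumann.

\begin{fact}\label{f:basic}
Let $G$ be sharply $2$-transitive on $X$, of characteristic $\neq 2$.
\begin{enumerate}[label=(\alph*)]
 \item Each $x\in X$ is fixed by exactly one involution $s_x$. The map $x\mapsto s_x$ is a bijection onto the set of involutions, and $gs_xg^{-1}=s_{gx}$.
 \item The translations form one conjugacy class. Their order is infinite or an odd prime.
 \item\label{f:neumann} The action is split if and only if $G$ has a non-trivial abelian normal subgroup. In that case the regular normal subgroup is abelian and consists of the translations and the identity.
\end{enumerate}
\end{fact}

\begin{lemma}\label{l:centralizer}
In this setting, a non-trivial element that commutes with a translation fixes no point.
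\end{lemma}
\begin{proof}
Suppose that $s_xs_y$ fixes $z$. Then $s_x$ and $s_y$ either both fix $z$ or both exchange $z$ with the same point, so they are equal. Hence translations fix no point. If $g$ commutes with a translation $\tau$ and fixes $z$, then it also fixes $\tau z\neq z$, so $g=1$.
\end{proof}

\subsection{Finite groups}
We use the Baer--Suzuki theorem \cite[Thm.~3.8.2]{Gor68} and Glauberman's $Z^*$-theorem \cite{Gla66}.

\begin{fact}\label{f:finite}
Let $S$ be a conjugacy class of involutions in a finite group $F$.
\begin{enumerate}[label=(\alph*)]
 \item\label{f:baer} If any two elements of $S$ generate a $2$-group, then $\subg S$ is a $2$-group.
 \item\label{f:zstar} If no two distinct elements of $S$ commute, then $S$ is central modulo the largest normal subgroup of $F$ of odd order.
\end{enumerate}
\end{fact}

\subsection{Locally compact groups}

\begin{fact}\label{f:lc}
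Let a $\sigma$-compact locally compact group $G$ act continuously and transitively on a locally compact space $X$.
\begin{enumerate}[label=(\alph*)]
 \item\label{f:open} The orbit maps $G\to X$ are open \cite[Prop.~2.1]{Kra03}.
 \item\label{f:weil} There is a non-zero $G$-invariant Radon measure on $X$ if and only if the modular functions of $G$ and $G_x$ agree on $G_x$. Such a measure is unique up to a scalar \cite[\S2.6]{Fol95}.
 \item\label{f:tits} If the action is sharply $2$-transitive and $X$ is not totally disconnected, then $X\cong\R^n$ and $G=\R^n\rtimes H$ with $H\leq\GL_n(\R)$ \cite{Tit52,Tit56}; see also \cite{Kra03}.
\end{enumerate}
\end{fact}

We also use van Dantzig's theorem: in a totally disconnected locally compact group, the compact open subgroups form a basis of identity neighbourhoods.

\section{The infinitesimal hyperbolic disc}\label{s:disc}

\subsection{The general construction}
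An element $x$ of an ordered field is \textbf{infinitesimal} if $|x|<1/n$ for all integers $n\geq1$.

\begin{definition}
A \textbf{scaled field} is a pair $(R,\Sigma)$ such that:
\begin{itemize}
 \item $R$ is an ordered field in which every positive element is a square;
 \item the set $P$ of positive infinitesimals of $R$ is non-empty;
 \item $\Sigma$ is a group of automorphisms of $R$ acting regularly on $P$.
\end{itemize}
\end{definition}

By the first condition, every automorphism of $R$ preserves the order, and hence $P$.

Fix a scaled field and an element $t\in P$. For $f\in P$ let $\sigma_f\in\Sigma$ be the element with $\sigma_f(t)=f$. Put $C=R(i)$, where $i^2=-1$, and extend $\Sigma$ to $C$ by fixing $i$. The absolute value $|z|=(z\bar z)^{1/2}\in R$ is multiplicative and satisfies the triangle inequality. Put
\[
 \D=\{z\in C\mid |z|\text{ is infinitesimal}\},\qquad \mathbb S=\{u\in C\mid |u|=1\}.
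\]

The matrices
\[
 \begin{pmatrix}\alpha&\beta\\ \bar\beta&\bar\alpha\end{pmatrix},\qquad \alpha\neq0,\quad \beta/\alpha\in\D,
\]
form a subgroup of $\GL_2(C)$. Indeed, the first row of a product is $(\alpha\alpha'+\beta\bar\beta',\ \alpha\beta'+\beta\bar\alpha')$, which lies in $\alpha\alpha'(1+\D)\times\alpha\alpha'\D$, and the first row of an inverse is a real multiple of $(\bar\alpha,-\beta)$.

This group acts on $\D$ by M\"obius transformations. Let $M$ be its image in $\PGL_2(C)$. Since $\D$ is infinite, $M$ acts faithfully on it. For $a\in\D$ and $u\in\mathbb S$ write
\[
 m_a(z)=\frac{z+a}{1+\bar az},\qquad r_u(z)=uz .
\]
The matrix above induces $m_ar_u$ with $a=\beta/\bar\alpha$ and $u=\alpha/\bar\alpha$. Every $u\in\mathbb S$ is of this form: take $\alpha=1+u$, or $\alpha=i$ if $u=-1$. Hence $M=\{m_ar_u\mid a\in\D,\ u\in\mathbb S\}$.

For $\sigma\in\Sigma$ we have $\sigma m_ar_u\sigma^{-1}=m_{\sigma a}r_{\sigma u}$. Therefore
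\[
 G(R,\Sigma)=M\Sigma=\{m_ar_u\sigma_f\mid a\in\D,\ u\in\mathbb S,\ f\in P\}
\]
is a group of permutations of $\D$.

\begin{theorem}\label{t:scaled}
For every scaled field, the action of $G(R,\Sigma)$ on $\D$ is sharply $2$-transitive, of characteristic $0$, and not split. All involutions lie in $M$. The expression $m_ar_u\sigma_f$ of an element is unique.
\end{theorem}
\begin{proof}
The element $m_ar_u\sigma_f$ sends $0$ to $a$. So the action is transitive, and the stabilizer of $0$ consists of the maps $r_u\sigma_f$. Such a map sends $t$ to $uf$. Each $z\in\D\setminus\{0\}$ equals $uf$ for exactly one pair $(u,f)\in\mathbb S\times P$, namely $(z/|z|,|z|)$. So the stabilizer of $0$ is regular on $\D\setminus\{0\}$. This proves sharp $2$-transitivity and the uniqueness of the expression.

The involution $s_0=r_{-1}$ fixes $0$, so the characteristic is not $2$. The involutions are therefore the elements $s_a=m_as_0m_a^{-1}$, which lie in $M$. Since $m_a^{-1}=m_{-a}=s_0m_as_0$, we get
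\[
 s_as_0=m_a^2=m_{2a/(1+|a|^2)} .
\]
Put $c=2t/(1+t^2)$. Taking $a=t$ and $a=it$ shows that $m_c$ and $m_{ic}$ are translations. For $x\in\D\cap R$ we have
\[
 m_c(x)-x=\frac{c(1-x^2)}{1+cx}>0,
\]
so $m_c$ has infinite order and the characteristic is $0$. Finally,
\[
 m_cm_{ic}(0)=\frac{(1+i)c}{1+ic^2}\ \neq\ \frac{(1+i)c}{1-ic^2}=m_{ic}m_c(0).
\]
So two translations fail to commute. By Fact~\ref{f:basic}\ref{f:neumann} the action is not split.
\end{proof}

\begin{remark}
The corresponding near-domain is $\D$, with unit element $t$ and operations
\[
 x\oplus y=\frac{x+y}{1+\bar xy},\qquad\quad x\odot y=\frac{x}{|x|}\,\sigma_{|x|}(y)\quad(x\neq0),\qquad\quad 0\odot y=0.
\]
\end{remark}

\begin{proof}[Proof of Theorem~\ref{t:germs}]
Let $R$ be the ring of real-valued germs, and let $t$ be the germ of the identity function. By the monotonicity theorem \cite[Ch.~3]{vdD98}, each element of $R$ is represented by a continuous function that is constant or strictly monotone. A non-zero germ thus has a sign, and $R$ is an ordered field. Positive germs have semialgebraic square roots.

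The positive infinitesimals are the positive germs tending to $0$. Each is represented by an increasing homeomorphism $(0,\epsilon)\to(0,\epsilon')$, whose inverse is again semialgebraic. So $P$ is a group under composition. The maps $\sigma_f(g)=g\circ f$, for $f\in P$, then form a group $\Sigma$ of automorphisms of $R$. Since $\sigma_f(t)=f$, this group is regular on $P$. Now apply Theorem~\ref{t:scaled}; the map \eqref{e:formula} is $m_ar_u\sigma_f$.
\end{proof}

\subsection{A complete scaled field}
Let $k$ be the field of real algebraic numbers. The \textbf{Levi-Civita field} $\LC$ over $k$ consists of the series $\sum_{q\in\Q}a_qt^q$ with $a_q\in k$ that have only finitely many non-zero terms below any given exponent. It is ordered by the sign of the lowest coefficient.

Let $v(z)$ be the lowest exponent in $z$. For the metric $e^{-v(z-z')}$ the field $\LC$ is complete, and the finite sums form a countable dense subring. The same holds for $C=\LC(i)$, and $\D=\{z\in C\mid v(z)>0\}$.

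A positive element of $\LC$ has the form $f=ct^\gamma(1+\eta)$, with $0<c\in k$ and $v(\eta)>0$. For $q\in\Q$ put
\[
 f^q=c^q\,t^{\gamma q}\sum_{n\geq0}\binom qn\eta^n .
\]
Then $q\mapsto f^q$ is a homomorphism into the positive elements, with $f^1=f$. In particular $f$ is a square. For $f\in P$ define
\[
 \sigma_f\Big(\sum a_qt^q\Big)=\sum a_qf^q .
\]
The series converges because $v(f^q)=qv(f)$, and
\begin{equation}\label{e:scale}
 v(\sigma_fz)=v(z)\,v(f).
\end{equation}
So $\sigma_f$ is continuous. It is multiplicative on finite sums, hence everywhere.

\begin{lemma}\label{l:LC}
With $\Sigma=\{\sigma_f\mid f\in P\}$, the pair $(\LC,\Sigma)$ is a scaled field. The maps $(f,z)\mapsto\sigma_f(z)$ and $(f,z)\mapsto\sigma_f^{-1}(z)$ are continuous on $P\times C$.
\end{lemma}
\begin{proof}
A $k$-algebra endomorphism of $\LC$ preserves the order. It therefore sends $t$ to some $f\in P$ and, by uniqueness of positive roots, $t^q$ to $f^q$. If it is continuous, it equals $\sigma_f$. So $\Sigma$ is the monoid of all continuous $k$-algebra endomorphisms. By \eqref{e:scale}, a bijective element of $\Sigma$ has its inverse in $\Sigma$.

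We show that every $\sigma_f$ is bijective. If $f=ct^\gamma$, the inverse is $\sigma_g$ with $g=(t/c)^{1/\gamma}$. Composing with such a map reduces the general case to $f=t(1+\eta)$ with $v(\eta)>0$. Then $N=\sigma_f-\mathrm{Id}$ satisfies $v(Nz)\geq v(z)+v(\eta)$, so $\sum_{n\geq0}(-N)^n$ converges pointwise to an inverse of $\sigma_f$. Thus $\Sigma$ is a group. It is regular on $P$ because $\sigma_f(t)=f$.

Let $f'=f(1+\eta)$ with $v(\eta)>0$, and let $z=\sum a_qt^q$. Then
\[
 \sigma_{f'}(z')-\sigma_f(z)=\sigma_{f'}(z'-z)+\sum a_qf^q\big((1+\eta)^q-1\big).
\]
The valuation of the right side is at least $\min\{v(z'-z)v(f),\ v(z)v(f)+v(\eta)\}$. This tends to infinity as $(f',z')\to(f,z)$, so the first map is continuous.

For the second, put $y=\sigma_f^{-1}(z)$ and $y'=\sigma_{f'}^{-1}(z')$. As $(f',z')\to(f,z)$ we have $\sigma_{f'}(y'-y)=z'-\sigma_{f'}(y)\to0$. Since eventually $v(f')=v(f)$, equation \eqref{e:scale} gives $y'\to y$.
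\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}\ref{m:polish}]
Let $G=G(\LC,\Sigma)$. By Theorem~\ref{t:scaled} only the topological assertions remain. The set $\D$ is an open additive subgroup of $C$, so it is Polish and has no isolated points. The set $\mathbb S$ is closed in $C$, and $P$ is open in $\LC$. Give $G$ the Polish topology of $\D\times\mathbb S\times P$.

By Lemma~\ref{l:LC}, the maps $(g,z)\mapsto gz$ and $(g,z)\mapsto g^{-1}z$ are continuous. So the orbit map $\Phi(g)=(g0,gt)$ is a continuous bijection onto the pairs of distinct points. Its inverse sends $(a,b)$ to $(a,y/|y|,|y|)$, where $y=m_{-a}(b)$. This is continuous, since the binomial series shows that the square root is continuous on positive elements. Hence $\Phi$ is a homeomorphism. Finally, $\Phi(g^{-1}g')=(g^{-1}(g'0),\,g^{-1}(g't))$ depends continuously on $(g,g')$, so $G$ is a topological group.
\end{proof}

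\section{Existence of a contracting element}\label{s:contraction}

\begin{assumption}\label{a:td}
A $\sigma$-compact locally compact group $G$ acts continuously and sharply $2$-transitively on a non-discrete, totally disconnected, locally compact space $X$. We fix $o\in X$ and write $H$ for its stabilizer.
\end{assumption}

We work under this assumption, for now in any characteristic. By transitivity $X$ has no isolated points. Fact~\ref{f:lc}\ref{f:open} has the following consequences.
\begin{itemize}
 \item $G$ is homeomorphic to the space of pairs of distinct points, so it is totally disconnected.
 \item For $x\neq o$, the map $a\mapsto ax$ is a homeomorphism from $H$ to $X\setminus\{o\}$.
 \item If $K\leq G$ is compact and open, then so is $U=Ko$. The group $K_o=K\cap H$ acts freely on $U\setminus\{o\}$, with compact open orbits.
\end{itemize}
Given such a $K$, let $\mu$ be the $K$-invariant Radon probability measure on $U$. It is positive on non-empty open sets.

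\begin{lemma}\label{l:distortion}
Let $g\in G$, and let $O\subseteq U$ be an orbit of $K'=K\cap g^{-1}Kg$ with $gO\subseteq U$. Then there is $\chi>0$ such that $\mu(gE)=\chi\,\mu(E)$ for all Borel sets $E\subseteq O$.
\end{lemma}
\begin{proof}
Both $\mu$ and $E\mapsto\mu(gE)$ are non-zero $K'$-invariant Radon measures on $O$.
\end{proof}

\begin{proposition}\label{p:contraction}
There are $h\in H$ and a neighbourhood $V$ of $o$ such that every neighbourhood of $o$ contains $h^nV$ for all large $n$.
\end{proposition}
\begin{proof}
Fix any compact open subgroup $K$. For $x\in U\setminus\{o\}$ put $w(x)=\mu(K_ox)>0$. For $\epsilon>0$ put
\[
 V_\epsilon=\{o\}\cup\{x\in U\setminus\{o\}\mid w(x)<\epsilon\}.
\]
Only finitely many $K_o$-orbits have measure at least $\epsilon$, so $V_\epsilon$ is open. The complement in $U$ of an open neighbourhood of $o$ is compact, so it meets only finitely many orbits. Hence the sets $V_\epsilon$ form a basis of neighbourhoods of $o$. As $o$ is not isolated, $w$ takes arbitrarily small values.

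Let $h\in H$. Put $K'=K\cap h^{-1}Kh$, $K'_o=K'\cap H$ and $O_h=K'o$. Then $hO_h\subseteq U$. Both $K'_o$ and $hK'_oh^{-1}$ are open subgroups of $K_o$. Since $K_o$ acts freely on $U\setminus\{o\}$, for $x\in O_h\setminus\{o\}$ we have
\[
 w(x)=[K_o:K'_o]\,\mu(K'_ox),\qquad w(hx)=[K_o:hK'_oh^{-1}]\,\mu(hK'_ox).
\]
By Lemma~\ref{l:distortion} there is thus a constant $\psi(h)>0$ such that
\[
 w(hx)=\psi(h)\,w(x)\qquad\text{for all }x\in O_h\setminus\{o\}.
\]
Evaluating near $o$ gives $\psi(h^{-1})=\psi(h)^{-1}$.

Suppose that $\psi(h)<1$ for some $h$. Choose $\epsilon$ with $V_\epsilon\subseteq O_h$. Then $h^nV_\epsilon\subseteq V_{\psi(h)^n\epsilon}$ for all $n\geq0$, and we are done.

It remains to exclude the case that $\psi$ is identically $1$. Given $h\in H$, choose $x\in U\setminus\{o\}$ with $V_{2w(x)}\subseteq O_h$. The level set of $w$ through $x$ is a compact subset of $O_h\setminus\{o\}$, and $h$ maps it into itself. Hence $\{h^n\mid n\geq0\}$ is relatively compact in $H$. As $h$ was arbitrary, every continuous homomorphism $H\to\R_{>0}$ is trivial. In particular the modular functions of $G$ and of $H$ are both trivial on $H$.

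By Fact~\ref{f:lc}\ref{f:weil}, $X$ carries a non-zero $G$-invariant Radon measure $\nu$, and we may scale it to agree with $\mu$ on $U$. Fix $x\neq o$. Under the homeomorphism $a\mapsto ax$, the restriction of $\nu$ to $X\setminus\{o\}$ becomes a left Haar measure on $H$. It is also right invariant, since $H$ is unimodular. So $\nu(K_oax)$ does not depend on $a\in H$. Thus $w$ is constant, which is a contradiction.
\end{proof}

\section{Commutativity of small translations}\label{s:small}

We keep Assumption~\ref{a:td} and now suppose that the characteristic is not $2$. Take $h$ and $V$ from Proposition~\ref{p:contraction}. Choose a compact open subgroup $K_1$ with $K_1o\subseteq V$, and put
\[
 K=(K_1\cap s_oK_1s_o)\subg{s_o},\qquad U=Ko\subseteq V.
\]
Then $K$ is a compact open subgroup, and $\{s_x\mid x\in U\}$ is a conjugacy class of $K$. Let $\mu$ be as before, and define
\[
 T=\overline{\subg{\,s_xs_y\mid x,y\in U\,}}.
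\]
This is a non-trivial closed normal subgroup of $K$. Let $T=\gamma_1\geq\gamma_2\geq\cdots$ be its closed lower central series and $T=T^{(0)}\geq T^{(1)}\geq\cdots$ its closed derived series. All their terms are normal in $K$, and $T^{(n)}\leq\gamma_{2^n}$.

Our goal is to show that $T$ is abelian. This is in the spirit of the theorem of Gl\"ockner and Willis that locally pro-$p$ contraction groups are nilpotent \cite{GW21}. We do not know in advance that the contraction group of $h$ is closed, so we argue directly. The finite group argument in the first lemma follows Glauberman's work on loops \cite{Gla64,Gla66}.

\begin{lemma}\label{l:prop}
There is a prime $p$ such that $\overline{\subg\tau}$ is pro-$p$ for every translation $\tau$. The group $T$ is pro-$p$.
\end{lemma}
\begin{proof}
Let $\tau=s_xs_y$ with $x\neq y$ in $U$, and let $A=\overline{\subg\tau}\leq K$. The involution $s_x$ inverts the abelian profinite group $A$. It does not lie in $A$, because $\tau^2\neq1$. So for $a\in A\setminus\{1\}$ the element $s_xa$ is an involution other than $s_x$, and $a$ is a translation. Choose such an $a$ in a Sylow pro-$p$ subgroup of $A$, for a suitable prime $p$. The first assertion follows because all translations are conjugate.

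Let $\bar K$ be the quotient of $K$ by an open normal subgroup. Let $\bar T$ be the image of $T$, and $S$ the image of $\{s_x\mid x\in U\}$. The product of any two elements of $S$ is a $p$-element. We must show that $\bar T$ is a $p$-group, and we may assume $S\neq\{1\}$. If $p=2$, this follows from Fact~\ref{f:finite}\ref{f:baer}.

Let $p$ be odd. Then distinct elements of $S$ do not commute, so $\bar T$ has odd order by Fact~\ref{f:finite}\ref{f:zstar}. Fix $s\in S$, and write $s^u=u^{-1}su$. Each $s'\in S$ is conjugate to $s$ by a power of $ss'$. Hence $\bar T$ is generated by the elements $ss^u$ with $u\in\bar T$.

For each prime $\ell$, the number of Sylow $\ell$-subgroups of $\bar T$ is odd, so $s$ normalizes one of them, say $Q_\ell$. If $\ell\neq p$ and $u\in Q_\ell$, then $ss^u$ is a $p$-element of $Q_\ell$ and is therefore trivial. So $C_{\bar T}(s)$ has $p$-power index, and $\bar T=C_{\bar T}(s)Q_p$. Writing $u=cq$ accordingly, we get $ss^u=ss^q\in Q_p$. Thus $\bar T=Q_p$.
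\end{proof}

\begin{lemma}\label{l:normal}
Let $N$ be a non-trivial normal subgroup of $K$. The orbits of $N$ in $U$ are open and are permuted transitively by $K$. If $x,y\in U$ lie in the same $N$-orbit, then $s_xs_y\in N$.
\end{lemma}
\begin{proof}
The orbits are permuted transitively because $K$ is transitive on $U$. If $N$ fixed $o$, it would fix the infinite set $U$ pointwise. So $No$ contains some $x\neq o$. Being $K_o$-invariant, $No$ then contains the open set $K_ox$, and hence is open. Finally, for $x\in U$ and $n\in N$ we have
\begin{equation}\label{e:commutator}
 s_xs_{nx}=(s_xns_x)\,n^{-1},
\end{equation}
which lies in $N$.
\end{proof}

\begin{lemma}\label{l:halving}
If $\gamma_{j+2}\neq1$, then $\mu(\gamma_{j+2}\,o)\leq\frac12\,\mu(\gamma_j\,o)$.
\end{lemma}
\begin{proof}
The set $\gamma_jo$ is a union of $\gamma_{j+2}$-orbits, which all have the same measure. So if the inequality fails, then $\gamma_j$ and $\gamma_{j+2}$ have the same orbits in $U$.

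In that case let $n\in\gamma_j$ and $x\in U$. Applying Lemma~\ref{l:normal} to $\gamma_{j+2}$ gives $s_xs_{nx}\in\gamma_{j+2}$. By \eqref{e:commutator}, this says that $s_x$ centralizes $\gamma_j/\gamma_{j+2}$. Hence $T$ centralizes $\gamma_j/\gamma_{j+2}$, that is, $\gamma_{j+1}=\gamma_{j+2}$. The lower central series of a pro-$p$ group has trivial intersection, so $\gamma_{j+2}=1$. This contradicts the hypothesis.
\end{proof}

\begin{proposition}\label{p:abelian}
The group $T$ is abelian.
\end{proposition}
\begin{proof}
Suppose that $T^{(1)}\neq1$. By Lemma~\ref{l:normal}, $T^{(1)}o$ is a neighbourhood of $o$. Since $U\subseteq V$, some power $g$ of $h$ satisfies
\[
 gU\subseteq T^{(1)}o\subseteq U.
\]
The group $gTg^{-1}$ is topologically generated by the elements $s_xs_y$ with $x,y\in gU$. So $gTg^{-1}\leq T^{(1)}$, again by Lemma~\ref{l:normal}. Taking derived subgroups gives $gT^{(n)}g^{-1}\leq T^{(n+1)}$ for all $n$, and by induction
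\begin{equation}\label{e:derived}
 g^nTg^{-n}\leq T^{(n)}\leq\gamma_{2^n}.
\end{equation}
In particular no $\gamma_j$ is trivial.

The group $K\cap g^{-1}Kg$ has finitely many orbits in $U$. By Lemma~\ref{l:distortion} there is thus $\lambda>0$ with $\mu(gE)\geq\lambda\,\mu(E)$ for all Borel sets $E\subseteq U$. Since $g$ fixes $o$, \eqref{e:derived} gives $g^n(To)\subseteq\gamma_{2^n}o$. Applying Lemma~\ref{l:halving} with $j=2,4,\dots,2^n-2$, we obtain
\[
 \lambda^n\,\mu(To)\ \leq\ \mu(\gamma_{2^n}o)\ \leq\ 2^{\,1-2^{n-1}}\qquad\text{for all }n\geq1.
\]
As $\mu(To)>0$, this is false for large $n$.
\end{proof}

\section{Proof of the splitting theorems}\label{s:proofs}

\subsection{Locally compact groups}

\begin{proof}[Proof of Theorem~\ref{t:main}\ref{m:split}]
By Fact~\ref{f:lc}\ref{f:tits} we may assume that $X$ is totally disconnected, so that Section~\ref{s:small} applies. Define
\[
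 N=\{g\in G\mid g\text{ commutes with }s_os_x\text{ for all $x$ in some neighbourhood of }o\},
\]
where the neighbourhood may depend on $g$. This is a subgroup of $G$, and $H$ normalizes it. It contains $T$ by Proposition~\ref{p:abelian}.

Since $o$ is not isolated, each element of $N$ commutes with a translation. So $N$ acts freely, by Lemma~\ref{l:centralizer}. The orbit $No$ is $H$-invariant and is not $\{o\}$, so it equals $X$. Hence $G=NH$, and $N$ is a regular normal subgroup.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:char0}]
Again we may assume that $X$ is totally disconnected. Let $N$ be the regular normal subgroup. It is abelian, and we write it additively. Its closure is abelian and transitive, hence regular, so $N$ is closed.

Let $A$ be a compact open subgroup of $N$. The non-zero elements of $N$ are translations. So by Lemma~\ref{l:prop}, $A$ is pro-$p$ and every element of $N/A$ has $p$-power order.

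The group $N$ is torsion-free, and each $\tau\in N$ is conjugate in $G$ to $p\tau$. So multiplication by $p$ is a continuous bijection of $N$, and it is open by Fact~\ref{f:lc}\ref{f:open}. Thus $A/pA$ is finite, which gives $A\cong\Z_p^n$ and $N=\bigcup_jp^{-j}A\cong\Q_p^n$. The orbit map identifies $N$ with $X$. The group $H$ acts on $N$ by continuous automorphisms, and these are $\Q_p$-linear.
\end{proof}

\subsection{Sharply $3$-transitive groups}
We first show that translations are conjugate to their fourth powers inside the linear group. The rest is a Zariski closure argument of the kind used in \cite{GG14,GMS15}.

\begin{proof}[Proof of Theorem~\ref{t:three}]
Let $W\unlhd G$ be generated by the involutions with a fixed point. Suppose that $W\leq\GL_n(F)$, with $F$ algebraically closed. By Fact~\ref{f:basic}, any two distinct points $x,y$ are fixed by a unique involution $s_{xy}$. Fix distinct points $\infty,0,1$. Let $B$ be the stabilizer of $\infty$, and write $s_x=s_{x\infty}$.

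Let $d\in B$ be the element that fixes $0$ and sends $1$ to $s_1(0)$. It conjugates $\tau=s_1s_0$ to $(s_1s_0s_1)s_0=\tau^2$. Put $e=d^{-1}(1)$. The involution $s_e=d^{-1}s_1d$ exchanges $0$ and $1$, so it commutes with $s_{01}$. Hence $s_{01}$ preserves $\{e,\infty\}$, the fixed set of $s_e$. Since $s_{01}$ does not fix $\infty$, we get $s_{01}(\infty)=e$.

Let $j\in W$ be the involution that fixes $1$ and exchanges $0$ and $\infty$. Then $jdj$ fixes $0$ and $\infty$, and sends $1$ to
\[
 js_{1\infty}(0)=s_{01}(\infty)=e.
\]
So $jdj=d^{-1}$, and $d^2=(djd^{-1})j\in W$. Thus $\tau$ is conjugate in $W$ to $\tau^4$. As $W$ is normal, the same holds for every translation of $B$.

It follows that the eigenvalues of translations are roots of unity of order dividing $4^{n!}-1$. So translations have only finitely many characteristic polynomials. Let $W_0=\subg{s_x\mid x\neq\infty}\unlhd B$, and let $\mathbf W$ be its Zariski closure. For fixed $x$, the characteristic polynomial of $s_xgs_xg^{-1}$ takes finitely many values as $g$ ranges over $W_0$, hence also as $g$ ranges over $\mathbf W$. It is therefore constant on the identity component $\mathbf W^\circ$, which means that
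\begin{equation}\label{e:unipotent}
 s_xgs_xg^{-1}\text{ is unipotent for all }g\in\mathbf W^\circ.
\end{equation}

Suppose that $F$ has characteristic $2$. Then unipotent elements have $2$-power order, whereas translations do not. By \eqref{e:unipotent}, the group $W_0\cap\mathbf W^\circ$ centralizes every $s_x$, so it is trivial. This is impossible, since $W_0$ is infinite. So $F$ has characteristic $\neq2$.

Let $\mathbf S$ be the quotient of $\mathbf W^\circ$ by its radical, and let $\theta$ be the automorphism of $\mathbf S$ induced by $s_x$. Since $\theta^2=1$, it is a semisimple automorphism, so it preserves a maximal torus \cite[Thm.~7.5]{Ste68}. By \eqref{e:unipotent} it fixes this torus pointwise. It therefore acts on each root subgroup by a sign.

Suppose that some sign is $-1$. Then $\theta$ acts on the corresponding image of $\mathrm{SL}_2$ as conjugation by $\mathrm{diag}(1,-1)$. This inverts the torus of matrices $\left(\begin{smallmatrix}a&b\\b&a\end{smallmatrix}\right)$ with $a^2-b^2=1$, contradicting \eqref{e:unipotent}. Hence $\theta$ is the identity.

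So $W_0$ acts trivially on $\mathbf S$ by conjugation, and by density so does $\mathbf W$. The semisimple group $\mathbf S$ is then abelian, hence trivial. Thus $W_0$ is infinite and virtually solvable. Its largest solvable normal subgroup is non-trivial and characteristic. The last non-trivial term of the derived series of that subgroup is an abelian normal subgroup of $B$. So $B$ is split, by Fact~\ref{f:basic}\ref{f:neumann}.
\end{proof}

\appendix
\section{Commutation need not be transitive on translations}\label{s:appendix}

We prove Theorem~\ref{t:commutation} by the HNN method of \cite{RT19,AT23,AG24}. Those papers require the maximal infinite dihedral subgroups to be almost malnormal. We only require that two of them share at most one involution, so that they may share translations.

Let $A=\Q\rtimes\Q^*$ and $D_\Q=\Q\rtimes\{\pm1\}\leq A$. The group $A$ acts sharply $2$-transitively by conjugation on its involutions, which all lie in $D_\Q$. In this appendix \emph{dihedral} means infinite dihedral, and a translation in any group is a product of two distinct involutions.

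\begin{definition}
A group $G\geq A$ is \textbf{admissible} if the following holds for any two distinct involutions $u,v$.
\begin{enumerate}[label=(\roman*)]
 \item\label{ad:sharp} The group $\subg{u,v}$ is dihedral and has trivial centralizer.
 \item\label{ad:line} The union of all dihedral subgroups containing $u$ and $v$ is either a dihedral subgroup or a conjugate of $D_\Q$. We call it the \textbf{line} through $u$ and $v$.
\end{enumerate}
\end{definition}

We record some properties of admissible groups.
\begin{itemize}
 \item A line is a directed union of dihedral groups. It is therefore the line through any two of its involutions, and distinct lines share at most one involution.
 \item By \ref{ad:sharp}, the normalizer of $D_\Q$ is $A$. The normalizer of a dihedral line $D$ embeds in the dihedral group $\mathrm{Aut}(D)$, so it equals $D$. In both cases every involution normalizing a line lies in it.
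 \item No involution $r$ commutes with a translation $uv$. Otherwise put $r'=uru=vrv$. If $r'=r$, then $u=r=v$, since distinct involutions do not commute. If $r'\neq r$, then $uv$ centralizes $\subg{r,r'}$. Both are impossible.
\end{itemize}

\begin{lemma}\label{l:hnn}
Let $G$ be admissible, let $D$ be a dihedral line, and let $\phi\colon D\to D_\Q$ be an embedding. Then $G'=\subg{G,t\mid tdt^{-1}=\phi(d),\ d\in D}$ is admissible.
\end{lemma}
\begin{proof}
Write $G'$ as a graph of groups with two vertices, carrying $G$ and $A$, joined by two edges, carrying $A$ and $D$. Call the vertices of the Bass--Serre tree \emph{old} or \emph{new} according to whether they are of type $G$ or $A$. The edges at an old vertex correspond to distinct lines of its stabilizer, and each edge stabilizer is the normalizer there of its line. At a new vertex, all edges but one are of type $D$. Let $u\neq v$ be involutions of $G'$.

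\emph{Case 1: $u$ and $v$ fix a common vertex.} Together they fix at most one edge at each old vertex. So their common fixed subtree is either a single old vertex, or contains a unique new vertex $c$ and lies in the star of $c$.

The centralizer of $\subg{u,v}$ preserves this subtree, so it fixes the single old vertex or $c$, respectively. It is therefore trivial. A dihedral group containing $\subg{u,v}$ contains it with finite index, so it fixes a vertex of this subtree. If the subtree is a single old vertex, \ref{ad:line} is thus inherited from $G$.

In the other case, suppose that such a dihedral group fixes an old vertex adjacent to $c$. It then lies in the line through $u$ and $v$ in that vertex group. This is the line of the edge leading to $c$, so the group also fixes $c$. Hence the union in \ref{ad:line} is the copy of $D_\Q$ at $c$.

\emph{Case 2: $u$ and $v$ fix no common vertex.} Then both act as reflections on the axis $\ell$ of $uv$. Let $F$ be the pointwise stabilizer of $\ell$. At each new vertex of $\ell$, one of the two adjacent edges of $\ell$ is of type $D$. So $F$ embeds in a dihedral group. By Case~1 it contains at most one involution. It does not have order $2$, since $u$ would then commute with another involution in a vertex group.

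So $F$ is trivial or infinite cyclic. In the latter case its generator is a translation in the stabilizer of each edge of type $D$ on $\ell$, and hence in the stabilizer of each vertex of $\ell$. An involution reflecting $\ell$ fixes a vertex of $\ell$ and normalizes $F$. It cannot centralize a translation, so it inverts $F$.

Let $E$ be generated by the involutions reflecting $\ell$, and let $E^+$ be its subgroup of even products. Then $E^+\cap F$ is central in $E^+$, with infinite cyclic quotient. So $E^+$ is free abelian of rank at most $2$. It is generated by the elements $ur$, with $r$ an involution reflecting $\ell$, so $u$ inverts it.

Every dihedral group containing $u$ and $v$ preserves $\ell$ and, as $F$ is torsion-free, lies in $E$. The union in \ref{ad:line} is thus the dihedral group generated by $u$ and the maximal cyclic subgroup of $E^+$ containing $uv$. Finally, an element centralizing $u$ and $v$ preserves $\ell$ and fixes the two centres of reflection. It lies in $F$, and is trivial because $u$ inverts $F$.
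\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:commutation}]
Let $G_0=A*(\Z^2\rtimes\subg s)$, where $s$ is an involution inverting $\Z^2=\subg{a,b}$. Conditions \ref{ad:sharp} and \ref{ad:line} hold in each factor. They pass to $G_0$ for pairs lying in a conjugate of a factor. For all other pairs the argument of Case~2 applies with $F=1$. So $G_0$ is admissible.

The group $D=\subg{s,a}$ is a dihedral line of $G_0$. Let $G_1$ be the extension given by Lemma~\ref{l:hnn}. The translation $a$ has a square root $c\in t^{-1}D_\Q t$, which is again a translation, and $a$ commutes with $b$ and $c$. In the Bass--Serre tree, $b$ and $c$ fix opposite ends of the edge with stabilizer $D$, and neither fixes that edge. Their fixed subtrees are therefore disjoint, so they do not commute.

Now apply Lemma~\ref{l:hnn} repeatedly to obtain countable admissible groups $G_1\leq G_2\leq\cdots$. By a diagonal enumeration we can arrange that every pair of distinct involutions eventually lies in a conjugate of $D_\Q$. The union is then $2$-transitive on its involutions, and it satisfies \ref{ad:sharp}. So its action on its involutions by conjugation is sharply $2$-transitive of characteristic $0$.
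\end{proof}

\end{document}
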